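# The Phase Transition of Random Clique-Free Graphs: A Free Energy Approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $r$, we determine the exponential rate of the probability that $G(n,p)$ contains no $K_r$, throughout the critical window $p=\Theta(n^{-2/(r+1)})$. Our analysis starts from a free energy that combines mean field and Bethe terms. We prove that each of its minimizers is constant or has $r-1$ equal blocks. The rate therefore has exactly one point of non-analyticity, which is of first order and which we locate. We also locate the symmetry breaking threshold for the lower tail of the clique count, up to an exponentially small error. Finally, we show that the rate has at least two points of non-analyticity when the number of edges is fixed. For large cliques, this answers a question of Jenssen, Perkins, Potukuchi, and Simkin: positively for $G(n,p)$ and negatively for $G(n,M)$.

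## I. Introduction

The probability that $G(n,p)$ has no copy of $K_r$ changes its behavior when $p$ is of order $n^{-2/(r+1)}$. Well below this scale, the number of cliques behaves like a Poisson variable [1]. Well above it, the probability is, on the logarithmic scale, that of being $(r-1)$-partite [2], [3]. The upper range is described by the *mean field* (MF) approximation [4]. For $p=cn^{-2/(r+1)}$ with small $c$, Jenssen, Perkins, Potukuchi, and Simkin [5], [6] obtained the rate from the uniform fixed point of *belief propagation* (BP).

Neither description covers the whole window. The MF approximation

- (+) detects global structure, such as a partition of the vertices;
- (−) can satisfy a hard constraint only by forbidding edges outright,

whereas the uniform BP fixed point

- (+) gives the correct cost of the hard constraints;
- (−) is wrong once global structure becomes favorable.

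Riegler et al. [8], building on [7], showed how to treat soft factors by MF and hard constraints by BP within one free energy, whose stationary points obey coupled fixed-point equations. In the critical window, a free energy of this kind is asymptotically exact. This was recently proved by Kwan and Pham [9] and by Jenssen et al. [10].

What remains is a non-convex minimization over graphons. Kwan and Pham solved it for triangles and found a single transition at $c\approx4.341$; see also Huang and Li [11]. We know of no solution for any other non-bipartite graph. For strictly 2-balanced non-bipartite graphs, it is shown in [6] that the rates in $G(n,p)$ and $G(n,M)$ are non-analytic somewhere. It is left open there to show that each rate has a unique such point, and to locate it.

Our main result is Theorem 3, which solves the minimization for all large cliques and settles this problem for $G(n,p)$. Theorem 4 shows that uniqueness fails for $G(n,M)$. The main tool, Lemma 3, bounds the count of cliques in a minimizer. We divide the pairs of points into soft pairs, which are estimated by a mean field bound, and hard pairs, which are avoided exactly. One variational inequality accounts for both kinds.

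All our theorems assume $r\ge r_0$, where $r_0$ is an absolute constant. It is very large and we have not optimized it. The cases $4\le r<r_0$ are not covered.

The rest of this section fixes notation. Section II recalls known results, Section III classifies the minimizers, and Section IV treats a fixed number of edges. Section V lists open questions. The proofs are in the Appendix.

### A. Notation

We put $q=r-1$, $m=\binom r2$, and $\kappa=1-1/q$. A *kernel* is a bounded symmetric measurable function $W:[0,1]^2\to[0,\infty)$. It is a *graphon* if $W\le1$. We ignore null sets and measure-preserving relabelings, and $|A|$ denotes Lebesgue measure.

We write $t_j(W)$ for the homomorphism density of $K_j$, and $t=t_r$. The density of $K_r$ minus an edge, with the ends of that edge fixed at $x$ and $y$, is $T_W(x,y)$. The graphon $W_{a,b}$ has $q$ blocks of equal measure, with value $a$ within blocks and $b$ between them. We use the functions
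$$\psi(u)=-u\log u,\qquad h(u)=1-u-\psi(u),\qquad g=h+\frac{\psi}{q},\qquad f=h+\frac{\psi}{m}.$$
On $[0,1]$, the functions $h,g,f$ are strictly convex and strictly decreasing. Moreover, $g(u)=1-u-\kappa\psi(u)\ge(1-u)/q$ and $h(e^{-L})\le L^2/2$. Limits in $n$ are taken with $r$ fixed. All other asymptotic notation refers to $r\to\infty$, with absolute constants.

## II. Known results

### A. The region-based free energy

We parametrize the window by $\beta>0$:
$$p_\beta=\big((r-2)!\,\beta\big)^{1/(m-1)}n^{-2/(r+1)},\qquad N_\beta=\binom n2p_\beta .$$
Give each pair of vertices a binary variable with a Bernoulli prior, and give each $r$-set a constraint that forbids a clique. In the terminology of [8], put the priors in the MF part and the constraints in the BP part. To first order, a pair with belief $p_\beta W(x,y)$ contributes $p_\beta h(W(x,y))$, and a constraint contributes the product of its $m$ beliefs. The total is $N_\beta F_\beta(W)$, where
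$$F_\beta(W)=\int h(W)+\frac\beta m\,t(W).$$
Let $\Phi(\beta)$ be the minimum of $F_\beta$ over graphons. It is attained, by compactness and lower semicontinuity [14], and it is concave in $\beta$.

The computation above only explains the form of $F_\beta$. Its exactness is the following theorem, which we state for cliques and in our normalization.

**Theorem 1** ([9], [10]). *Fix $r\ge3$ and $\beta>0$. If $p=(1+o(1))p_\beta$, then*
$$\lim_{n\to\infty}-N_\beta^{-1}\log\mathbb P\big(G(n,p)\text{ is }K_r\text{-free}\big)=\Phi(\beta).$$

### B. The lower tail problem

For $\rho\in[0,1]$, let $\mathrm{LT}(\rho)$ be the problem of minimizing $\int h(W)$ over graphons with $t(W)\le\rho^m$. It governs the lower tail of the clique count when $n^{-2/(r+1)}\ll p\ll1$ [4]. Zhao [12] showed that the constant $\rho$ is optimal for $\rho$ near $1$ but not for $\rho$ near $0$. Chin [13] proved that a single threshold separates the two regimes. To our knowledge, its location was not known for any clique larger than a triangle.

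### C. Two inequalities for clique densities

**Lemma 1.** *If $W$ is a graphon and $c=\int(1-W)\le1/(j-1)$, then* [15], [16]
$$t_j(W)\ge\prod_{i=1}^{j-1}(1-ic).\tag{1}$$
*For every kernel $W$* [17],
$$t(W)\le\Big(\int W^q\Big)^{r/2}.\tag{2}$$

We often combine (1) with $\prod_{i<q}(1-i/q)=q!/q^q\ge e^{-q}$.

## III. Minimizers of the combined free energy

### A. Fixed-point equations

There are two kinds of stationarity. One comes from varying the beliefs. The other comes from reweighting the points, as in Zykov symmetrization.

**Lemma 2.**

1. *If $W$ solves $\mathrm{LT}(\rho)$, there is $\lambda\in[0,1]$ such that*
$$\int g(W(x,y))\,dy=g(\lambda)\quad\text{for all }x.\tag{3}$$
*Moreover, $\int h(W)\ge h(\lambda)$, with equality only if $W\equiv\lambda$.*
2. *If $W$ minimizes $F_\beta$, then it solves $\mathrm{LT}(t(W)^{1/m})$ and*
$$W=\exp(-\beta T_W).\tag{4}$$

*Proof:* See Appendix A.

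The only constant solution of (4) is $\rho_\beta=e^{-L}$, where $Le^{(m-1)L}=\beta$. Its free energy is $f(\rho_\beta)$. Comparison with this constant and with $W_{0,1}$ gives
$$\Phi(\beta)\le\min\{f(\rho_\beta),\,1/q\}.\tag{5}$$

### B. Soft and hard pairs

Equation (3) gives every point the same budget. The next lemma shows that spending it uniformly produces the fewest cliques, except possibly when $\int h(W)$ is close to the Turán value $1/q$.

**Lemma 3.** *Let $\varepsilon=e^{-50}/2500$ and $r\ge r_0$. Suppose that a graphon $W$ satisfies (3) with $h(\lambda)\le1/q$. Then $t(W)\ge\lambda^m$, or else*
$$\int h(W)\ge\frac{1-2\varepsilon}{q}\quad\text{and}\quad t\big(1-h(W)\big)\le e^{r/2}\,t(W)^{9/\sqrt r}.\tag{6}$$

*Proof:* See Appendix B.

**Theorem 2.** *Let $r\ge r_0$. Every non-constant solution of $\mathrm{LT}(\rho)$ satisfies $q\int h(W)\ge1-e^{-3r}$. Hence the constant $\rho$ is the unique solution if $qh(\rho)<1-e^{-3r}$. It is not a solution if $qh(\rho)>1$.*

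*Proof:* See Appendix C.

### C. The phase transition

Let $L_1>0$ be the solution of $f(e^{-L})=1/q$, that is, of
$$e^{-L}\Big(1+\frac{m-1}{m}L\Big)=\frac{r-2}{r-1}.$$
Put $\beta_1=L_1e^{(m-1)L_1}$. Note that $L_1=(1+o(1))\sqrt{2/r}$.

**Theorem 3.** *For $r\ge r_0$ there is $\beta_*>0$ with the following properties.*

1. *If $\beta<\beta_*$, the unique minimizer of $F_\beta$ is the constant $\rho_\beta$.*
2. *If $\beta>\beta_*$, the minimizer is unique and has the form $W_{a,b}$, with $a\le\exp(-\beta e^{-r})$ and $1-b\le\beta\exp(-\beta e^{-r})$.*
3. *$\Phi$ is analytic on $(0,\beta_*)$ and on $(\beta_*,\infty)$, and $\Phi'$ jumps at $\beta_*$.*
4. *$1-\exp(-e^r)\le\beta_*/\beta_1\le1$.*

*Proof:* See Appendix D.

*Remark 1.* Theorems 1 and 3 give the rate for every $\beta$ as a minimum over two numbers:
$$\Phi(\beta)=\min_{a,b\in[0,1]}\Big\{\frac{h(a)}q+\kappa h(b)+\frac{\beta}{mq^r}\sum_{\chi:[r]\to[q]}a^{\iota(\chi)}b^{m-\iota(\chi)}\Big\}.$$
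Here $\iota(\chi)$ counts the pairs on which $\chi$ agrees. The point $\beta_*$ is the largest $\beta$ for which the minimum is attained with $a=b$. In terms of $p=cn^{-2/(r+1)}$, the transition lies at $c=1+(\sqrt2+o(1))/\sqrt r$.

## IV. Application to graphs with a given number of edges

Let $\pi_M$ be the probability that $G(n,M)$ is $K_r$-free. It is nonincreasing in $M$. Define
$$\widehat\Phi(\beta)=\limsup_{n\to\infty}-N_\beta^{-1}\log\pi_{\lfloor N_\beta\rfloor}.$$
Theorem 3 determines $\widehat\Phi$ for small and for large arguments.

**Lemma 4.** *Let $r\ge r_0$ and $\beta\ne\beta_*$. Let $d=\int W$, where $W$ minimizes $F_\beta$. Then $G(n,p_\beta)$, conditioned to be $K_r$-free, has $(d+o(1))N_\beta$ edges with high probability, and*
$$\widehat\Phi(\beta d^{m-1})=\frac{\Phi(\beta)-h(d)}{d}.$$

*Proof:* See Appendix E.

In particular, the edge density of the conditioned graph jumps at $\beta_*$. The densities that it skips contain more than one transition.

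**Theorem 4.** *For $r\ge r_0$, the function $\widehat\Phi$ is non-analytic at some point of $(0,r]$ and at some point of $[e^{\sqrt r},\infty)$.*

*Proof:* See Appendix F.

*Remark 2.* The rates in [6] differ from $\Phi$ and $\widehat\Phi$ only by analytic changes of variable and nonvanishing analytic factors. The number of non-analytic points is therefore the same. The use of analytic continuation to detect a transition is taken from [5].

## V. Conclusion and Outlook

For all large cliques, we classified the minimizers of the free energy that governs the critical window. In $G(n,p)$ there is one transition, from a homogeneous graph directly to an almost $(r-1)$-partite one. In $G(n,M)$ there are at least two.

We expect Theorem 3 to hold for every $r\ge4$, but Lemma 3 is too wasteful for small $r$. It also remains to find the number of transitions in $G(n,M)$ and the intermediate phases. Finally, we do not know whether some other strictly 2-balanced graph has several transitions in $G(n,p)$.

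## Appendix

### A. Proof of Lemma 2

1) Let $z$ be bounded with $\int z=0$, and let $\delta$ be small. Replace Lebesgue measure by $(1+\delta z(x))\,dx$, and replace $W$ by
$$W(x,y)\,\big[(1+\delta z(x))(1+\delta z(y))\big]^{-1/q}.$$
Each vertex of $K_r$ has degree $q$, so $t$ is unchanged. Truncation at $1$ increases neither $t$ nor $\int h$, and the result can be relabeled as a graphon. Hence the derivative of $\int h$ at $\delta=0$ vanishes. This derivative equals $2\iint z(x)g(W(x,y))\,dx\,dy$, which proves (3).

Let $d(x)=\int W(x,y)\,dy$ and $Y(x)=\int\psi(W(x,y))\,dy$. Jensen's inequality and (3) give $d(x)\ge\lambda$, with equality only if $W(x,\cdot)\equiv\lambda$. Also, (3) reads $d(x)+\kappa Y(x)=\lambda+\kappa\psi(\lambda)$, so $Y(x)\le\psi(\lambda)$. Therefore
$$\int h(W)=g(\lambda)-\frac1q\int Y(x)\,dx\ge h(\lambda),$$
with equality only if $W\equiv\lambda$.

2) The first claim is immediate. Put $W'=\exp(-\beta T_W)$. The derivative of $F_\beta$ at $W$ in the direction of $W'$ is $\int(\log W-\log W')(W'-W)$. This is negative unless $W=W'$. ∎

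### B. Proof of Lemma 3

Put $U=-\log W$, $\ell=-\log\lambda$, $\gamma=g(\lambda)$, and $\eta=r^{-2}$. Call a pair *hard* if $W<r^{-3}$ there, and *soft* otherwise. On hard pairs, $g(W)\ge h(W)\ge1-\eta$. Let $\alpha(x)$ be the measure of the hard partners of $x$, and let $\theta=q\int\alpha$.

The function $G(u)=g(e^{-u})$ has slope $\omega=\lambda(1/q+\kappa\ell)$ at $\ell$. From $h(\lambda)\le1/q$ and (3),
$$\ell\le\frac2{\sqrt r},\qquad q\gamma\le1+\lambda\ell,\qquad \max\Big\{\kappa\lambda\ell,\frac1{2r}\Big\}\le\omega\le\frac3{\sqrt r},\qquad q\alpha(x)\le1+\frac3{\sqrt r}.\tag{7}$$
The function $G$ is convex on $[0,1-1/(q-1)]$ and concave afterwards. At $u=3\log r$, its tangent at $\ell$ has value $o(1)$, while $G\ge1-\eta$. Hence
$$G(u)\ge\gamma+\omega(u-\ell)\quad\text{for }0\le u\le3\log r.\tag{8}$$
Setting $u=0$ gives $\gamma\le\omega\ell$.

**Case 1: $\theta\le1-\varepsilon$.** We show that $t(W)\ge\lambda^m$.

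Call $x$ *light* if $q\alpha(x)\le1-\varepsilon/2$, and let $\nu$ be the measure of the other points. Markov's inequality gives $\nu\le2\theta$ and $\nu\le1-\varepsilon/2$. Let $k=\lceil r^{3/4}\rceil$.

Choose $z_1,\dots,z_r$ in turn. Given $z_1,\dots,z_j$, let $\Lambda_j$ be the set of points that form a soft pair with each of them. If $j<k$, keep only the light points in $\Lambda_j$. Choose $z_{j+1}$ uniformly from $\Lambda_j$. With $\mu_j=|\Lambda_j|$ and $S_j=\sum_{i\le j}\alpha(z_i)$, we have
$$1-\mu_j\le S_j+\nu\mathbf 1_{j<k}.\tag{9}$$
The first $k$ points are light, so (7) gives $S_j\le1+3/\sqrt r-\varepsilon k/(2q)$ for $j\le q$. From (7) and (9) we obtain
$$\mu_j\ge\frac\varepsilon4\ \ (j<k),\qquad\mu_j\ge\frac34\ \ (k\le j\le q/8),\qquad\mu_j\ge\frac{\varepsilon}{4r^{1/4}}\ \ (j\le q).\tag{10}$$

Changing measure and applying Jensen's inequality yields
$$\log t(W)\ge\sum_{j=0}^q\mathbb E\Big[\log\mu_j-\frac1{\mu_j}\sum_{i\le j}\int_{\Lambda_j}U(z_i,y)\,dy\Big].$$
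The hard partners of $z_i$ lie outside $\Lambda_j$ and use at least $(1-\eta)\alpha(z_i)$ of the budget (3). By (8), therefore,
$$\omega\int_{\Lambda_j}\big(U(z_i,y)-\ell\big)\,dy\le\gamma(1-\mu_j)-(1-\eta)\alpha(z_i).$$
We sum over $i$ and use $\log\mu_j\ge-(1-\mu_j)/\mu_j$, (9), and $\gamma\le\omega\ell$. Since $\sum_{j\le q}j=m$, this gives
$$\log t(W)+m\ell\ge\sum_{j=0}^q w_j\,\mathbb E\frac{S_j}{\mu_j}-\sum_{j<k}(1+j\ell)\,\mathbb E\frac{\nu}{\mu_j},\qquad w_j=\frac{1-\eta-j\gamma}{\omega}-1.\tag{11}$$
By (7), we have $w_j\ge-3$ for all $j\le q$. Moreover, $w_j\ge0$ for $j\le q-10\sqrt r$, and $w_j\ge\sqrt r/7$ for $j\le q/2$.

We first bound the negative terms in (11). The last sum is $O((k+k^2\ell)\theta)=O(r\theta)$. By (10), each $z_i$ has conditional density $O(r^{1/4})$, so $\mathbb ES_q=O(r^{1/4}\theta)$. The $O(\sqrt r)$ terms with $w_j<0$ thus have total size $O(\sqrt r\cdot r^{1/4}\cdot r^{1/4}\theta)=O(r\theta)$.

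For the positive terms, let $k\le i\le q/8$. By (7) and (10), every point $y$ satisfies
$$\mathbb P(y\notin\Lambda_i)\le\alpha(y)\Big(\frac{4k}\varepsilon+\frac q6\Big)\le\frac12 .$$
Hence $\mathbb E\alpha(z_{i+1})\ge\mathbb E\int_{\Lambda_i}\alpha\ge\theta/(2q)$. It follows that $\mathbb ES_j\ge\theta/40$ for $q/16\le j\le q/8$. These indices contribute $\Omega(r^{3/2}\theta)$ to (11), so its right-hand side is nonnegative for large $r$.

**Case 2: $\theta>1-\varepsilon$.** The hard pairs give $\int h(W)\ge(1-\eta)\theta/q\ge(1-2\varepsilon)/q$. By (7), the integral of $g(W)$ over the soft pairs is at most $2\varepsilon/q$.

Put $\varsigma=10/\sqrt r$ and $V=W(1+U)^{1+\varsigma}$, with $V=0$ where $W=0$. Then
$$\log V=(1+\varsigma)\log(1+U)-U\le\min\{\varsigma U,\varsigma^2/2\}.$$
Thus $V^q\le e^{50}$ everywhere, and $V^q\le e^{1/2}$ where $U\le1/(20\sqrt r)$. On hard pairs, $V\le1$. The remaining pairs are soft and have $g(W)\ge1/(1200r)$, so their measure is at most $2500\varepsilon=e^{-50}$. Hence $\int V^q\le e^{1/2}+1\le e$, and (2) gives $t(V)\le e^{r/2}$.

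Finally, $1-h(W)=W(1+U)=W^\vartheta V^{1-\vartheta}$ with $\vartheta=\varsigma/(1+\varsigma)\ge9/\sqrt r$. Hölder's inequality gives $t(1-h(W))\le t(W)^\vartheta t(V)^{1-\vartheta}$, which proves (6). ∎

### C. Proof of Theorem 2

Let $W$ solve $\mathrm{LT}(\rho)$, put $c=\int h(W)$, and suppose that $qc<1-e^{-3r}$. The constant $\rho$ is feasible, so Lemma 2 gives $h(\lambda)\le c\le h(\rho)$. In particular, Lemma 3 applies.

If $t(W)\ge\lambda^m$, then $\lambda\le\rho$. Hence $h(\lambda)=c=h(\rho)$, and $W\equiv\rho$ by Lemma 2.

Otherwise (6) holds. Then $h(\rho)\ge(1-2\varepsilon)/q$, so $\log(1/\rho)\ge1.4/\sqrt r$ and $t(W)\le\rho^m\le\exp(-0.6r^{3/2})$. Applying (1) to the graphon $1-h(W)$ gives
$$e^{-r}(1-qc)\le t\big(1-h(W)\big)\le e^{r/2-5.4r}.$$
This contradicts $1-qc>e^{-3r}$.

For the last assertion, note that $t(W_{0,1})=0$ and $\int h(W_{0,1})=1/q$. ∎

### D. Proof of Theorem 3

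Let $W$ be a non-constant minimizer of $F_\beta$. Steps 1 to 4 determine $W$. We keep the notation $U$, $\gamma$, $Y(x)$ from above and put $Y=\int Y(x)\,dx$.

**Step 1: $Y$ is small and $\beta$ is large.** By (4),
$$Y(x)=\beta\int W(x,y)T_W(x,y)\,dy,\qquad Y=\beta t(W).$$
So $\Phi(\beta)=\int h(W)+Y/m$, while $\gamma=\int h(W)+Y/q$. Lemma 2, Theorem 2, and (5) give
$$Y\le re^{-3r},\qquad\gamma\le\frac{1+Y}q,\qquad\beta\ge\exp(0.6r^{3/2}).\tag{12}$$
For the last bound, write $\rho_\beta=e^{-L}$. Then $(1-e^{-3r})/q\le f(\rho_\beta)\le L^2/2+L/m$, so $L\ge1.4/\sqrt r$.

By (3),
$$\int(1-W(x,y))\,dy=\gamma+\kappa Y(x),\qquad\text{so}\qquad\int(1-W)\le\frac1q+Y.\tag{13}$$

**Step 2: an approximate partition.** By (1) and (13), $t_q(W)\ge e^{-r}$. Draw $(z_1,\dots,z_q)$ with density $\prod_{i<j}W(z_i,z_j)/t_q(W)$, which is at most $e^r$. Put
$$\varphi_0(y)=\prod_{l}W(z_l,y),\qquad\varphi_i(y)=\prod_{l\ne i}W(z_l,y)\quad(1\le i\le q).$$
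Consider the three quantities
$$\sum_lY(z_l),\qquad\int\varphi_0,\qquad\sum_{i\ge1}\iint W(y,y')\varphi_i(y)\varphi_i(y')\,dy\,dy'.$$
Their expectations are at most $qe^rY$, $e^rt(W)$, and $qe^rt(W)$, respectively. As $t(W)=Y/\beta$, we can fix the $z_l$ so that all three quantities are at most $e^{-r}$. Then (12) and (13) give $\int\varphi_i\ge1/q-2e^{-r}$ for $i\ge1$.

Let $A_i$ be the set on which $\varphi_i$ is the largest of $\varphi_1,\dots,\varphi_q$, with ties broken by index. On $A_j$ with $j\neq i$, we have $\varphi_i^2\le\varphi_i\varphi_j\le\varphi_0$. Therefore $\int_{A_i}\varphi_i\ge1/q-2e^{-r/2}$. Since the $A_i$ partition $[0,1]$,
$$|A_i|=\frac1q+O(re^{-r/2}),\qquad\sum_i\int_{A_i}(1-\varphi_i)=O(re^{-r/2}).$$
The bound on the third quantity now gives $\sum_i\int_{A_i\times A_i}W=O(re^{-r/2})$. Combining this with (13) and $\sum_i|A_i|^2\ge1/q$, we get
$$\sum_{i\ne j}\int_{A_i\times A_j}(1-W)\le e^{-r/3}.\tag{14}$$

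**Step 3: pointwise bounds.** Fix $x$ and put $u=W(x,\cdot)$. Suppose that $\int_{A_i}u\ge r^{-5}$ for every $i$. Draw $y_i\in A_i$ independently, with densities proportional to $u$. These densities are at most $r^5$, so (14) gives $\mathbb E\prod_{i<j}W(y_i,y_j)\ge1/2$. Then $Y(x)\ge\beta r^{-5q}/2>1$, which is impossible because $\psi\le1$.

So there is an index $i=i(x)$ with $\int_{A_i}u<r^{-5}$. By Jensen's inequality,
$$\int_{A_i}g(u)\ge|A_i|\,g(2r^{-4})\ge\frac1q-O(r^{-5}\log r).$$
This nearly exhausts the budget $\gamma$. Since $g(u)\ge(1-u)/q$, it follows that
$$\int_{[0,1]\setminus A_i}(1-u)\le r^{-3}.\tag{15}$$

Let $B_i=\{x:i(x)=i\}$. Call a pair *inner* if both points lie in the same $B_i$, and *outer* otherwise. For $x,y\in B_i$, restrict the integral defining $T_W(x,y)$ to placements with one point in each $A_j$, $j\ne i$. By (14) and (15),
$$T_W(x,y)\ge(1-o(1))\frac{(q-1)!}{q^{q-1}}\ge e^{-r}.$$
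Hence $W\le a_0:=\exp(-\beta e^{-r})$ on inner pairs.

Any $r$ points contain an inner pair. So $t(W)\le a_0$, and on outer pairs $T_W\le a_0$ and $U\le\beta a_0$. Thus $g(W)$ is $1-O(\beta a_0)$ on inner pairs and $O(\beta a_0)$ on outer pairs. By (3), every non-null $B_i$ has measure $\gamma+O(\beta a_0)$. By (12), all $q$ of these sets must then be non-null.

**Step 4: rigidity.** Let $W'$ be any non-constant minimizer for the same $\beta$, possibly $W$ itself. Let its classes be $B_j'$ and its budget $\gamma'$. Let $\Delta$ be the least number that bounds all of the following:

- the differences $\big||B_i|-|B'_j|\big|$, for all $i,j$;
- the differences $|W(x,y)-W'(x',y')|$, for almost all choices in which both pairs are inner or both are outer.

Put $\delta=\beta^3a_0$. By (12), $\delta\le\beta^3e^{-\sqrt\beta}=o(1)$.

Take two pairs of the same kind. Match the classes of $W$ with those of $W'$ so that the classes of $x,y$ correspond to those of $x',y'$. The $r-2$ integration points in $T=T_W(x,y)$ and $T'=T_{W'}(x',y')$ can be coupled to lie in matched classes, except with probability $r^2\Delta/2$. Comparing the two products factor by factor gives $|T-T'|\le r^2\Delta$.

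For inner pairs we have $U,U'\ge\beta e^{-r}$, so (4) yields
$$|W-W'|\le r^2\beta a_0\Delta,\qquad|g(W)-g(W')|\le\delta\Delta .$$
For outer pairs, every product contains an inner factor. This factor is at most $a_0$ and obeys the bound just proved. Hence $|T-T'|\le r^2\beta a_0\Delta+r^2a_0\Delta$, and both $|W-W'|$ and $|g(W)-g(W')|$ are at most $\delta\Delta$.

Subtracting (3) for $x'\in B'_j$ from (3) for $x\in B_i$ now gives
$$\gamma-\gamma'=(1-o(1))\big(|B_i|-|B_j'|\big)+O(\delta\Delta)\quad\text{for all }i,j.$$
Both partitions have total measure $1$, so $|B_i|-|B'_j|$ is nonnegative for some $i,j$ and nonpositive for some $i,j$. Hence $\gamma-\gamma'=O(\delta\Delta)$, and then $|B_i|-|B'_j|=O(\delta\Delta)$ for all $i,j$. Altogether $\Delta=O(\delta\Delta)$, so $\Delta=0$.

Taking $W'=W$ shows that $W=W_{a,b}$, with $a\le a_0$ and $1-b\le\beta a_0$. Taking $W'$ arbitrary shows that $(a,b)$ is determined by $\beta$.

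**Step 5: the transition.** Let $\mathcal C$ be the set of $\beta$ that have a constant minimizer, and $\mathcal T$ the set of $\beta$ that have a non-constant one. These sets cover $(0,\infty)$. They are closed, by continuity of $\Phi$ and Step 4. By (12), $\mathcal C$ contains all small $\beta$. By (5), $\mathcal C\subseteq(0,\beta_1]$.

If $W$ and $W'$ are minimizers at $\beta<\beta'$, then $t(W')\le t(W)$. A constant minimizer has $t\ge e^{-mL_1}\ge\exp(-r^{3/2})$, while a non-constant one has $t\le a_0<\exp(-r^{3/2})$. So no point of $\mathcal T$ lies to the left of a point of $\mathcal C$. It follows that $\mathcal C=(0,\beta_*]$ and $\mathcal T=[\beta_*,\infty)$ for some $\beta_*$. This proves 1) and 2).

On $(0,\beta_*)$, the function $\Phi=f(\rho_\beta)$ is analytic. On $\mathcal T$, uniqueness makes $(a,b)$ continuous in $\beta$, and (4) reads
$$a=e^{-\beta P(a,b)},\qquad b=e^{-\beta Q(a,b)}.$$
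Here $P$ and $Q$ are polynomials whose first derivatives are at most $m$ on $[0,1]^2$, and $a$ divides $Q$. The Jacobian $J$ of the right-hand sides has one off-diagonal entry of size $O(m\beta)$. Its other entries are $O(m\beta a_0)$. Hence $\det(I-J)=1-o(1)$, and the implicit function theorem shows that $a$, $b$, and $\Phi$ are analytic on $(\beta_*,\infty)$. Away from $\beta_*$ we have $\Phi'=t(W)/m$, and this jumps at $\beta_*$. This proves 3).

At $\beta_*$ both minimizers are present, so
$$\frac1q\ge f(\rho_{\beta_*})\ge\frac{h(a)}q\ge\frac{1-(1+\beta_*)a_0}q .$$
For $L\asymp r^{-1/2}$, the derivative of $f(e^{-L})$ is at least $L/2$, and the derivative of $\log(Le^{(m-1)L})$ is $O(r^2)$. Thus $0\le\log(\beta_1/\beta_*)\le\beta_*^3a_0\le\exp(-e^r)$, which proves 4). ∎

### E. Proof of Lemma 4

Write $N=N_\beta$ and $\Phi=\Phi(\beta)$, and let $E$ be the number of edges of $G(n,p_\beta)$. Exponential tilting and Theorem 1 give
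$$\frac1N\log\mathbb E\big[e^{yE};\,K_r\text{-free}\big]\to\Lambda(y):=e^y-1-e^y\,\Phi(\beta e^{(m-1)y}).$$
Since $\beta\Phi'(\beta)=Y/m$, we have $\Lambda'(0)=1-\int h(W)-Y=d$. Chernoff's bound now shows that $E=(d+o(1))N$ with high conditional probability.

For every $M=(d+o(1))N$, we have $\mathbb P(E=M)=\exp(-(h(d)+o(1))N)$ and $\mathbb P(E=M)\,\pi_M\le\mathbb P(K_r\text{-free})$. Hence
$$-\log\pi_M\ge(\Phi-h(d)+o(1))N.$$
By the concentration of $E$ and the pigeonhole principle, equality holds for some such sequence $M$.

The map $\beta\mapsto\beta d^{m-1}$ is nondecreasing, because $\Lambda$ is convex. It is analytic and non-constant on each side of $\beta_*$, so it is strictly increasing. Now apply the equality at a parameter $\beta'>\beta$, use the monotonicity of $\pi_M$, and let $\beta'\downarrow\beta$. This gives the matching upper bound for $M=\lfloor dN\rfloor$. Since $dN=N_{\beta d^{m-1}}$, the lemma follows. ∎

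### F. Proof of Theorem 4

The event that all edges cross a fixed balanced $q$-partition shows that
$$\widehat\Phi\le\log\frac q{q-1}<\frac rm.\tag{16}$$
Lemma 4, applied to constant minimizers, gives $\widehat\Phi(\beta)=\beta/m$ for small $\beta$. If $\widehat\Phi$ were analytic on $(0,r]$, this identity would extend to $\beta=r$, contrary to (16).

Now put $\beta_0=e^{\sqrt r}$, and suppose that $\widehat\Phi$ is analytic at every point of $[\beta_0,\infty)$. We show that its value at $\beta_0$ must come from a kernel with $q$ blocks, and then that two blocks do better.

**Continuation of the $q$-block branch.** For $s\in(0,1)$, let $V_s=W_{s,1}/\int W_{s,1}$. Put
$$D(s)=\int V_s\log V_s,\qquad\tau(s)=t(V_s).$$
Both functions are analytic, and $D(s)$ is the binary relative entropy of $s/(q-1+s)$ with respect to $1/q$. Thus $D'<0$, and $D'(s)\to-\infty$ as $s\to0$. Also $\tau'(0)>0$ and $\tau(1)=1$. For $d>0$,
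$$F_\beta(dV_s)=h(d)+d\Big(D(s)+\frac{\beta d^{m-1}}m\,\tau(s)\Big).$$
For $\beta>\beta_*$, the minimizer is $dV_s$ with $s=a/b$. Stationarity in $s$ gives
$$\beta d^{m-1}=R(s):=-mD'(s)/\tau'(s).$$
As $\beta\to\infty$, the ratio $s$ tends continuously to $0$. Lemma 4 therefore shows that, for all small $s>0$,
$$\widehat\Phi(R(s))=D(s)+\frac{R(s)\tau(s)}m.\tag{17}$$

Let $(0,s_1)\subseteq(0,1)$ be the largest interval on which $\tau'>0$ and $R>\beta_0$. By analyticity, (17) holds on all of it, and (16) gives $R\tau\le r$ there. As $\tau(1)=1$ and $\beta_0>r$, this forces $s_1<1$. It also keeps $R$ bounded near $s_1$, so $\tau'(s_1)>0$. Hence $R(s_1)=\beta_0$, and (17) gives
$$D(s_1)\le\widehat\Phi(\beta_0),\qquad\beta_0\,\tau(s_1)\le r.\tag{18}$$

**A two-block competitor.** Let $\xi=\sqrt5\,r^{-3/4}$. Let $V$ be the kernel with two equal blocks that equals $1-\xi$ within blocks and $1+\xi$ between them. For $\sigma=\pm1$, we have $1-\xi\sigma=\sqrt{1-\xi^2}\,e^{-\sigma\operatorname{artanh}\xi}$. Any $r$ signs satisfy $\sum_{i<j}\sigma_i\sigma_j\ge-r/2$. Therefore
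$$t(V)\le\exp\Big(-\frac{m\xi^2}2+\frac r2\operatorname{artanh}\xi\Big)=\exp\big(-(\tfrac54-o(1))\sqrt r\big).$$
Moreover, $I:=\int V\log V=(2.5+o(1))r^{-3/2}$.

Let $M=\lfloor N_{2\beta_0}\rfloor$, and fix a balanced bipartition of the vertices. With probability $\exp(-(I+o(1))M)$, exactly $\lfloor(1-\xi)M/2\rfloor$ edges of $G(n,M)$ lie within the parts. Given this event, the expected number of cliques is $(1+o(1))M(2\beta_0/m)\,t(V)$. Put $\zeta=6\beta_0t(V)/m=e^{-\Omega(\sqrt r)}$. With conditional probability at least $1/2$, the number of cliques is at most $\zeta M$. In that case some choice of $\lceil\zeta M\rceil$ edges meets every clique.

Deleting $\lceil\zeta M\rceil$ uniformly random edges from $G(n,M)$ produces $G(n,M')$, where $M'=M-\lceil\zeta M\rceil$. Hence
$$\pi_{M'}\ge e^{-(I+o(1))M}\binom M{\lceil\zeta M\rceil}^{-1}.$$
Since $M'\ge N_{\beta_0}$, the monotonicity of $\pi_M$ gives
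$$\widehat\Phi(\beta_0)\le2^{1/(m-1)}\big(I+\zeta\log(e/\zeta)\big)\le2.6\,r^{-3/2}.\tag{19}$$

**Contradiction.** Put $y=1-s_1$. For $u\le v$, the binary relative entropy of $u$ with respect to $v$ is at least $(v-u)^2/(2v)$. This gives $D(s_1)\ge(1-o(1))y^2/(2r)$. By (18) and (19), $y^2\le(5.2+o(1))/\sqrt r$. Applying (1) to $W_{s_1,1}$, we get
$$\log\tau(s_1)\ge\sum_{j=1}^q\Big[\log\Big(1-\frac{jy}q\Big)+\frac{jy}q\Big]=-(1+o(1))\frac{ry^2}6\ge-0.9\sqrt r .$$
Thus $\beta_0\tau(s_1)\ge e^{0.1\sqrt r}>r$, contrary to (18). ∎
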